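\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\def\g{{\bf g}}
\def\M{{\bf M}}
\def\E{{\bf E}}
\def\T{{\bf T}}
\def\D{{\bf D}}
\def\Dh{\widehat{\D}}
\def\RRR{{\mathbb R}}
\def\SSS{{\mathbb S}}
\def\AAA{{\mathcal A}}
\def\BB{{\mathcal B}}
\def\CC{{\mathcal C}}
\def\DD{{\mathcal D}}
\def\HH{{\mathcal H}}
\def\II{{\mathcal I}}
\def\NN{{\mathcal N}}
\def\RR{{\mathcal R}}
\def\WW{{\mathcal W}}
\def\Lie{{\mathcal L}}
\def\Ric{\mathrm{\bf Ric}}
\def\vol{\mathrm{vol}}
\def\la{\lambda}
\def\ga{\gamma}
\def\si{\sigma}
\def\eps{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Uniqueness of the Myers--Perry black holes]{On the uniqueness of the Myers--Perry black holes in five dimensions}
\author{Claude}
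\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth, stationary, asymptotically flat vacuum black hole in $4+1$ dimensions, with non-degenerate horizon, is a Myers--Perry solution provided that the second Betti number of its exterior vanishes. The metric is not assumed to be analytic, to have any rotational symmetry, or to be close to a known solution, and the horizon is not assumed to be connected. The black ring shows that a topological hypothesis is needed. Instead of extending a Killing vector-field from the horizon, we construct one globally, by solving a Dirac equation in an auxiliary charged space-time.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

This paper is concerned with the symmetries of stationary black holes in smooth Ricci flat manifolds. The basic question is the following:

\textit{Let $\E$ be the exterior of an asymptotically flat vacuum black hole, with stationary Killing vector-field $\T$. Must $\E$ carry other Killing vector-fields, and enough of them to determine the metric?}

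In dimension four, for real analytic metrics, the answer is given by the theorems of Hawking, Carter and Robinson, see \cite{HE}, \cite{ChCo}, and see \cite{HKWX} for several black holes. The smooth case is much harder. Ionescu and Klainerman \cite{IoKl2} proved that Killing vector-fields extend across strongly pseudo-convex hypersurfaces, and showed by examples that local information does not suffice in general. Global results were obtained under a condition on the bifurcation sphere \cite{IoKl}, near Kerr \cite{AlIoKl}, and in the absence of trapped null geodesics orthogonal to $\T$ \cite{Ra1}. Very recently Huang, Li, Li and Zhu \cite{HLLZ}, building on work of Radu \cite{Ra2}, removed these conditions for a single non-degenerate black hole.

In dimension five there is a second difficulty, which is present even for analytic metrics. The analogues of the Kerr metrics are the Myers--Perry metrics \cite{MyPe},
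\begin{equation}\label{MP}
\begin{split}
-dt^2&+\frac{\mu}{q^2}\big(dt-a\sin^2\vartheta\,d\phi_1-b\cos^2\vartheta\,d\phi_2\big)^2+q^2\Big(\frac{r^2dr^2}{\Delta}+d\vartheta^2\Big)\\
&+(r^2+a^2)\sin^2\vartheta\,d\phi_1^2+(r^2+b^2)\cos^2\vartheta\,d\phi_2^2,
\end{split}
\end{equation}
where $q^2=r^2+a^2\cos^2\vartheta+b^2\sin^2\vartheta$ and $\Delta=(r^2+a^2)(r^2+b^2)-\mu r^2$. They have a non-degenerate horizon when $|a|+|b|<\sqrt\mu$. The uniqueness theorems of Morisawa--Ida \cite{MoId} and Hollands--Yazadjiev \cite{HoYa} assume \emph{two} commuting rotational symmetries. The rigidity theorem \cite{HIW}, \cite{MoIs} requires analyticity and guarantees only \emph{one}, and Reall \cite{Re} has conjectured that black holes with no further symmetry exist. Without the two rotations, uniqueness was known for static solutions \cite{GIS}, but not, to our knowledge, for rotating ones.

We resolve both difficulties for exteriors with no two-dimensional homology. Our setting is the following.

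\begin{definition}\label{regular}
A regular stationary exterior is an oriented, time-oriented, Ricci flat Lorentz manifold with boundary $(\M,\g)$, $\M=\RRR_t\times\Sigma$, smooth up to the boundary, such that $\T=\partial_t$ is Killing and the following conditions hold.

{\bf GR.} $\Sigma$ is a simply connected $4$-manifold with compact boundary $S\neq\emptyset$, and is the union of a compact set and an end $\{x\in\RRR^4:r=|x|>R_0\}$ on which $\T$ is timelike. The function $t$ is temporal, i.e. $dt(X)>0$ for all future causal $X\neq0$. Every point of $\E=\RRR\times(\Sigma\setminus S)$ lies both in the chronological future and in the chronological past of $\RRR\times\{r>R_0\}$.

{\bf AF.} For some $\mu>0$ and some constant antisymmetric matrix $J$,
\begin{equation*}
\begin{split}
&\g_{00}=-1+\mu r^{-2}+O_4(r^{-3}),\qquad \g_{0i}=J_{ik}x^kr^{-4}+O_4(r^{-4}),\\
&\g_{ik}=(1+\tfrac12\mu r^{-2})\delta_{ik}+O_4(r^{-3}),
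\end{split}
\end{equation*}
where $O_m(r^{-a})$ denotes a function whose derivatives of order $l\le m$ are $O(r^{-a-l})$.

{\bf HZ.} The boundary $\HH=\RRR\times S$ is null and non-expanding, and future timelike vectors point out of $\M$ along it. It is non-degenerate: it has a $\T$-invariant future null generator $L$ with $\D_LL=\varkappa L$, for some function $\varkappa>0$.
\end{definition}

These are the customary hypotheses. See \cite[Sections 2 and 4]{ChCo} for the derivation of the product structure, the smoothness of the horizon and simple connectivity from more primitive ones. The exteriors of the metrics \eqref{MP}, $|a|+|b|<\sqrt\mu$, with their future horizons attached, are regular in this sense. Let
\begin{equation*}
f=-\g(\T,\T),\qquad \Omega=-*(\T^\flat\wedge d\T^\flat).
\end{equation*}
The twist $\Omega$ is the pull-back of a smooth $2$-form on $\Sigma$, which is closed because $\Ric(\g)=0$. Our main result is the following:

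\begin{theorem}\label{main}
Assume that $(\M,\g)$ is a regular stationary exterior with $H^2(\Sigma;\RRR)=0$. Then $(\E,\g)$ is isometric to the exterior of a Myers--Perry black hole with $|a|+|b|<\sqrt\mu$, by an isometry which takes $\T$ to $\partial_t$. The same is true, more generally, if $\Sigma$ is spin and $\Omega$ is exact on $\Sigma$.
\end{theorem}

In particular $\g$ is analytic in $\E$, it has two commuting rotational symmetries, and the horizon is connected. For example, if $\Sigma$ is the complement of finitely many balls in $\RRR^4$, then there is only one ball and the solution is \eqref{MP}. The hypothesis on $\Sigma$ cannot simply be dropped, in view of the black ring \cite{EmRe} and the black Saturn \cite{ElFi}. In dimension six and higher the analogous statement is expected to be false, since other black holes with spherical horizon have been found numerically \cite{DSW}, \cite{EFM}. We do not treat degenerate horizons.

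The proof uses a family of charged space-times. If $\Omega=dB$ on $\Sigma$ and $\la\in[0,1]$, we write $\g=-f\theta^2+\ga$, where $\theta=-\T^\flat/f$, and set
\begin{equation}\label{family}
H=1-\la^2f,\qquad \g_\la=-\frac{f}{H^2}(\theta+\la^3B)^2+H\ga,\qquad A_\la=\frac{\la}{H}(f\theta+\la B).
\end{equation}
These fields extend smoothly across $f=0$. This is the Harrison transformation of five-dimensional minimal supergravity, see \cite{CvYo}, \cite{BCC}. It changes the light cones, and could a priori create closed timelike curves. Our second theorem excludes this. Notice that $B$ changes sign with the orientation of $\M$.

\begin{theorem}\label{causal}
Assume that $(\M,\g)$ is a regular stationary exterior and $\Omega=dB$, with $B$ normalized at infinity as in \eqref{Bend}. Then $f<1$. Moreover, for at least one of the two orientations of $\M$ and for every $\la\in[0,1]$, there is a smooth, compactly supported function $u$ on $\Sigma$ such that $t+u$ is temporal for $\g_\la$ on $\M$.
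\end{theorem}

The important value is $\la=1$, where the flat end closes up into a cylindrical throat, asymptotic to the near-horizon geometry of the supersymmetric black hole of \cite{BMPV}. We show that the throat has zero energy, so that Witten's argument \cite{Wi}, in the form of \cite{GHHP} and \cite{GKLTT}, produces a Killing spinor. Its current is a causal Killing vector-field $V$ of $\g_1$, defined on all of $\M$, with $[\T,V]=-\kappa V$ and $\kappa>0$. The flow of $V$ carries every point of $\E$ to infinity. Hence $\g_1$ coincides with its own asymptotic model, and this determines $\g$. No unique continuation is used, so trapped null geodesics in the ergo-region play no role.

Several ideas come from the four-dimensional work mentioned above. The use of the degenerate limit of a Harrison family in the rigidity problem is due to Radu \cite{Ra2}, as is the idea of preserving causality along the family through a bound on proper time. The comparison of areas in Lemma \ref{jless} is adapted from \cite{HLLZ}. Those papers conclude with the area--charge inequality, which is not sharp here because the throat rotates, and they use maximal hypersurfaces, which we avoid. For static metrics the spinorial argument involves the two conformal metrics used in \cite{BuMa} and \cite{GIS}.

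In section \ref{charged} we study the family \eqref{family}. We prove Theorem \ref{causal} in section \ref{proofcausal} and Theorem \ref{main} in section \ref{proofmain}.

\section{The charged family}\label{charged}

We rescale so that $\mu=1$, and extend $r$ to $\Sigma$ with $r\le R_0$ off the end. Let $\phi_s$ be the flow of $\T$; \emph{stationary} means invariant under $\phi_s$. Causal curves are future directed and locally Lipschitz, timelike curves are piecewise smooth, and $\Delta t$ is the increment of $t$ along a curve. \emph{Length} means Lorentzian length.

We use freely the limit curve theorem, the upper semicontinuity of length, and the following \emph{push-up} property, see \cite{HE}, \cite{BEE}. A causal curve can be deformed into a nearby timelike curve with the same endpoints, unless it is a null geodesic. If the endpoints may move on spacelike submanifolds, the same holds unless the geodesic is orthogonal to them and has no focal points in its interior.

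\subsection{The norm of $\T$}\label{normT}

Let $|\cdot|_e$ be the norm of a stationary Riemannian metric on $\M$ which is Euclidean on the end. Let $\rho\geq0$ be a stationary defining function of $\HH$, constant on the end, with $\D\rho=L$ on $\HH$. Future causal vectors satisfy
\begin{equation}\label{speed}
|X|_e\le C\,dt(X),\qquad X(\rho)\le C\rho|X|_e.
\end{equation}
By Gronwall's inequality, a causal curve which starts on $\HH$ stays on $\HH$, and therefore follows a generator. For the same reason causal diamonds in $\E$ are compact, so $\E$ is globally hyperbolic.

\begin{lemma}\label{fless}
We have $f<1$ in $\M$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{fless}]
By Galloway's splitting theorem \cite{Ga}, a globally hyperbolic space-time with $\Ric(X,X)\geq0$ for timelike $X$, which contains a complete maximizing timelike geodesic, is the metric product of $\RRR$ and a complete Riemannian manifold. Since timelike geodesics leave $\E$ through $\HH$, there is no complete maximizing timelike geodesic in $\E$.

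On $\HH$ we have $f\le0$. Suppose $f(p)\geq1$, $p\in\E$. Let $c_n$ be a maximizing unit speed geodesic from $p$ to $\phi_n(p)$, of length $\ell_n\geq n$. If $\ell_n=n$ for all $n$, the orbit of $p$ is a complete maximizing geodesic, which is impossible. Otherwise, by superadditivity, $\ell_n\geq(1+2\eta)n$ for some $\eta>0$ and infinitely many $n$. For $R$ large, an arc in $\{r\geq R\}$ has length at most $(1+\eta)\Delta t$. So $c_n$ spends proper time at least $\eta n$ in $\{r\le R\}$.

Also $\int|\dot c_n|_e\le Cn$, by \eqref{speed}. The Hardy--Littlewood maximal inequality gives a constant $C'$ and parameters $s_n\in[\eta n/4,\ell_n-\eta n/4]$ such that
\begin{equation*}
r(c_n(s_n))\le R,\qquad \Big|\int_{s_n}^s|\dot c_n|_e\Big|\le C'|s-s_n|\quad\text{ for all }s\in[0,\ell_n].
\end{equation*}
After translation in $t$, a subsequence of the geodesics $c_n(s_n+\cdot)$ converges to a unit timelike geodesic $\RRR\to\M$. It cannot meet $\HH$, where it would leave $\M$, and it is maximizing. This is again a contradiction.
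\end{proof}

\subsection{Explicit calculations}

Assume from now on that $\Omega=dB$ on $\Sigma$. By Lemma \ref{fless}, $H>0$ for all $\la\in[0,1]$. We may rewrite \eqref{family} as $A_\la=\la H^{-1}(\la B-\T^\flat)$ and
\begin{equation}\label{Pform}
\g_\la=H\g(P\cdot,P\cdot),\qquad PX=X+\Big(\frac{1-H^{-3/2}}{f}\T^\flat+\frac{\la^3}{H^{3/2}}B\Big)(X)\,\T.
\end{equation}
The map $P$ is smooth, also where $f=0$, and $P\T=H^{-3/2}\T$. Thus $\g_\la$ is a smooth family of stationary Lorentz metrics on $\M$, with $\g_0=\g$ and $\vol_{\g_\la}=H\vol_\g$. We call $X$ future directed for $\g_\la$ if $PX$ is future directed for $\g$.

For a $2$-form $F$ let $|F|^2=\frac12F_{ab}F^{ab}$ and $(F\circ F)_{ab}=F_{ac}F_b{}^c$. Hodge duals are defined by $\alpha\wedge*\alpha=|\alpha|^2\vol$.

\begin{proposition}\label{fieldeq}
The metric $\g_\la$ and the $2$-form $F=dA_\la$ satisfy
\begin{equation}\label{sugra}
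\Ric(\g_\la)=\tfrac32F\circ F-\tfrac12|F|^2\g_\la,\qquad d*F=F\wedge F,
\end{equation}
where all operations refer to $\g_\la$. In particular $\Ric(\g_\la)(X,X)\geq0$ for every $\g_\la$-causal vector $X$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{fieldeq}]
Consider a stationary metric $-N^2\theta'^2+h$, with $\theta'(\T)=1$, and a closed stationary $2$-form $F$. Write
\begin{equation*}
e^0=N\theta',\qquad \vol=e^0\wedge\vol_h,\qquad W=Nd\theta',\qquad F=E\wedge e^0+M,
\end{equation*}
with $E$ and $M$ horizontal. By the Kaluza--Klein formulas, \eqref{sugra} is equivalent to the following system, in which all operations refer to $h$:
\begin{align}
&d*E=(M-*W)\wedge M,\label{kk1}\\
&d(N*M)=2NE\wedge M,\qquad d(N^2*W)=3N^2E\wedge*M,\label{kk2}\\
&N^{-1}\Delta N+\tfrac12|W|^2=|E|^2+\tfrac12|M|^2,\label{kk3}\\
&\Ric(h)-N^{-1}\nabla^2N=\tfrac32(M\circ M-E\otimes E)-\tfrac12W\circ W+\tfrac12(|E|^2-|M|^2)h.\label{kk4}
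\end{align}

Assume first that $f>0$, and let $v=\sqrt f$, $w=v\,d\theta$. In the rest of this calculation unmarked operations refer to $\ga$. We have $\Omega=v^2*w$, and the vacuum equations give
\begin{equation*}
\Delta v=-\tfrac12v|w|^2,\qquad \Ric(\ga)-v^{-1}\nabla^2v=-\tfrac12w\circ w.
\end{equation*}
Let $z=\la v$, $\Phi=\la f/H$ and $\theta'=\theta+\la^3B$. Then $A_\la=\Phi\theta'+\la^2B$, $h=H\ga$, and
\begin{equation}\label{fields}
N=\frac vH,\qquad E=\frac{d\Phi}{N}=\frac{2dz}{H},\qquad W=\frac{w+z^3*w}{H},\qquad M=\frac{zw+z^2*w}{H}.
\end{equation}
Since $*_hE=2*dz$ and $M-*W=zw-*w$, both sides of \eqref{kk1} equal $-z|w|^2\vol_\ga$. The equations \eqref{kk2} follow from $d\Omega=0$, $H^{-1}=1+\la\Phi$, and
\begin{equation*}
M=\Phi\,d\theta+\frac{\la^2}{H}\Omega,\qquad N*M=\Phi^2d\theta+\frac{\la}{H^2}\Omega,\qquad N^2*W=\Phi^3d\theta+\frac{1}{H^3}\Omega.
\end{equation*}
Equation \eqref{kk3} follows from
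\begin{equation*}
|W|^2-|M|^2=(1+z^2)|w|^2,\qquad \frac{\Delta_hN}{N}=\frac{4|dz|^2}{H^3}-\frac{(1+z^2)|w|^2}{2H^2}.
\end{equation*}
By the formulas for a conformal change, the left side of \eqref{kk4} is
\begin{equation*}
-\frac12w\circ w-\frac{6}{H^2}dz\otimes dz+\Big(\frac{2|dz|^2}{H^2}-\frac{z^2|w|^2}{2H}\Big)\ga.
\end{equation*}
So \eqref{kk4} reduces to $3M\circ M-W\circ W-|M|^2\ga=-Hw\circ w-z^2|w|^2\ga$. The traces agree, by the formula for $|W|^2-|M|^2$. The traceless part of $w\circ w$ is bilinear in the self-dual and anti-self-dual parts $w^\pm$, so the traceless parts agree because $3(z^2-z^4)-(1-z^6)=-H^3$.

Where $f<0$ the same calculation applies, with $v$ and $\vol_\ga$ imaginary. By continuity it remains to consider an open set on which $f\equiv0$. There $i_\T d\T^\flat=df=0$ and $|d\T^\flat|^2=-\square f=0$, so $d\T^\flat=\T^\flat\wedge\alpha$ with $\alpha(\T)=0$. Hence $\Omega=0$, and after a local change of $t$ we may assume $B=0$. Then $\g_\la=\g-3\la^2\T^\flat\otimes\T^\flat$ and $F=-\la d\T^\flat$. The dual of $F$ is the same for $\g$ and $\g_\la$, so $d*F=0=F\wedge F$. The two connections differ by $-3\la^2(\T_a\D_b\T^c+\T_b\D_a\T^c)$. This tensor is traceless and its quadratic contribution to the Ricci tensor vanishes, so $\Ric(\g_\la)$ is its divergence $6\la^2\D_a\T_c\D_b\T^c=\frac32F\circ F$. As $|F|^2=0$, this proves \eqref{sugra}.

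Finally, \eqref{sugra} gives $\Ric(\g_\la)(X,X)=|E|^2+\frac12|M|^2\geq0$, where now $E,M$ are the electric and magnetic parts of $F$ relative to an arbitrary unit timelike vector $X$.
\end{proof}

\subsection{The horizon and the end}

\begin{lemma}\label{horizon}
Every $\g_\la$ satisfies {\bf HZ}. For at least one orientation of $\M$ there is $\mathfrak a>0$ such that, for all $\la\in[0,1]$, every $\g_\la$-spacelike section $\{t+u=0\}$ of $\HH$ has $\g_\la$-area at least $\mathfrak a$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{horizon}]
Since $d\rho\circ P=d\rho$, we have $\g_\la^{-1}(d\rho,d\rho)=H^{-1}\g^{-1}(d\rho,d\rho)=2H^{-1}\varkappa\rho+O(\rho^2)$. So $\HH$ is null and non-degenerate for $\g_\la$, and future timelike vectors point outward. Along $\HH$ the $\g_\la$-gradient of $\rho$ is $L_\la=H^{-1}(L-\la^3B(L)\T)$.

Write $\vol_\g=d\rho\wedge\varpi$. Up to a fixed sign, the area form of $\HH$ for $\g_\la$ is
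\begin{equation*}
i_{L_\la}(H\varpi)=i_L\varpi-\la^3B(L)\,i_\T\varpi.
\end{equation*}
The first term is closed because $\HH$ is non-expanding for $\g$. The second is closed because it is the pull-back of a $3$-form on $S$. Thus $\HH$ is non-expanding for $\g_\la$. The integral of the area form over a section is $\mathfrak a+\la^3\mathfrak a'$, where $\mathfrak a$ is the $\g$-area of $S$. The constant $\mathfrak a'$ changes sign with $B$, and we choose the orientation so that $\mathfrak a'\geq0$.
\end{proof}

We turn to the end. A \emph{Hopf form} is the $1$-form dual to a Killing vector-field of constant length $1$ on the unit sphere $S^3$, pulled back radially. Splitting $J$ according to $\mathfrak{so}(4)=\mathfrak{su}(2)\oplus\mathfrak{su}(2)$, we have
\begin{equation*}
\theta=dt+\tfrac12r^{-2}(j_+\si_++j_-\si_-)+O_4(r^{-4}),\qquad j_\pm\geq0,
\end{equation*}
for Hopf forms $\si_\pm$ such that $d(r^{-2}\si_+)$ is self-dual and $d(r^{-2}\si_-)$ is anti-self-dual in $\RRR^4$. Both have norm $2\sqrt2r^{-4}$, so
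\begin{equation}\label{jinv}
j_\pm=\lim_{r\to\infty}\frac{|\Omega^\pm|_\ga}{\sqrt2(1-f)^2}.
\end{equation}
A change of orientation exchanges $j_+$ and $j_-$. For \eqref{MP} with $\mu=1$ these two numbers are $|a+b|$ and $|a-b|$.

A closed $2$-form of size $O_3(r^{-5})$ has a primitive of size $O_3(r^{-4})$, by radial integration from infinity. Since the end is simply connected we may therefore assume, after adding an exact form to $B$, that
\begin{equation}\label{Bend}
B=\tfrac12r^{-2}(j_+\si_+-j_-\si_-)+O_3(r^{-4}).
\end{equation}
We write $j=j_+$ and $\si=\si_+$, so that $\theta+B=dt+jr^{-2}\si+O_3(r^{-4})$.

Let $\BB=\RRR_\tau\times(\RRR^4\setminus\{0\})_y$, $Y=|y|^2$, and $\delta_R(\tau,y)=(R^{-2}\tau,Ry)$. It follows from {\bf AF} that, in $C^2_{loc}(\BB)$,
\begin{equation}\label{bmpv}
\delta_R^*\g_\la\to-\frac{(Yd\tau+j\si)^2}{(1+Y)^2}+\frac{1+Y}{Y}|dy|^2\qquad\text{ as }\la\to1,\quad R=(1-\la^2)^{-1/2}.
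\end{equation}
This is the metric of \cite{BMPV}. Similarly, as $R\to\infty$,
\begin{equation}\label{throat}
\delta_R^*A_1\to A_\infty:=Yd\tau+j\si,\qquad \delta_R^*\g_1\to\g_\infty:=-A_\infty^2+\frac{dY^2}{4Y^2}+g_{S^3}.
\end{equation}

\section{Proof of Theorem \ref{causal}}\label{proofcausal}

Let $\II$ be the set of $\la\in[0,1]$ for which $\g_\la$ has a temporal function $t+u$, with $u$ smooth and compactly supported on $\Sigma$. Then $0\in\II$, and $\II\cap[0,1)$ is open in $[0,1)$, because these metrics are asymptotically flat, locally uniformly in $\la$. For $\la\in\II\cap[0,1)$ the inequalities \eqref{speed}, with $t+u$ in place of $t$, and their consequences hold for $\g_\la$. We first give a criterion for a limit of points of $\II$ to belong to $\II$. We then verify it, which is easy except at $\la=1$.

By {\bf GR}, any two orbits of $\T$ in $\E$ are joined by a $\g$-timelike curve. By \eqref{Pform}, the projection of this curve to $\Sigma$ also lifts to a $\g_\la$-timelike curve. By compactness, two orbits over a compact set $K\subseteq\Sigma\setminus S$ can be joined in this way with $|\Delta t|\le C_K$, uniformly in $\la\in[0,1]$. If $\la\in\II$, a causal curve which returns to its initial orbit has $\Delta t\geq0$. Therefore, for $\la\in\II$,
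\begin{equation}\label{QM}
\Delta t\geq-C_K\quad\text{ for every }\g_\la\text{-causal curve with endpoints over }K.
\end{equation}

\subsection{A criterion for the existence of a temporal function}

\begin{proposition}\label{closed}
Assume that $\la_n\in\II\cap[0,1)$ and $\la_n\to\la_*$. Assume that for every large $R$ there are $R'>R$ and $c_0>0$ with the following properties:

(i) $t$ is temporal on $\{r\geq R\}$ for $\g_{\la_*}$, and for $\g_{\la_n}$ when $n$ is large;

(ii) for $n$ large, every $\g_{\la_n}$-causal curve with endpoints in $\{r\geq R'\}$ which meets $\{r\le R\}$ has $\Delta t\geq c_0$.

Then $\la_*\in\II$.
\end{proposition}

A compact $\g_{\la_*}$-timelike curve is $\g_{\la_n}$-timelike for $n$ large. By push-up, \eqref{QM} and (ii) therefore hold for $\g_{\la_*}$ as well. By (i) and (ii), the set $\{t=0,\,r\geq R'\}$ is $\g_{\la_n}$-achronal. We fix $R_1$ so large that, for $n$ large, $t$ is temporal on $\{r\geq R_1-1\}$ and $\{t=0,\,r\geq R_1-1\}$ is achronal. We let $R_2=R'$ and $c_0$ correspond to $R=R_1$. Notice that $R_2$ may be increased at will.

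\begin{lemma}\label{length}
The $\g_{\la_*}$-timelike curves contained in a given compact subset of $\E$ have bounded length.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{length}]
Call a curve \emph{admissible} if it is $\g_{\la_n}$-causal for some large $n$, lies in $\{r\le R_2\}$, and has both endpoints on $\{r=R_2\}$. Such curves have $\Delta t\geq0$. Let $\ell(s)$ be the supremum of the $\g_{\la_n}$-lengths of the admissible curves with $\Delta t\le s$, and let $\ell(s)=0$ for $s<0$. We may assume that the given compact set lies in $\{r<R_2\}$. The curves in the lemma then extend to admissible curves with bounded $\Delta t$. So it suffices to show that $\ell(s)<\infty$ for all $s$, and this follows by induction from
\begin{equation}\label{induct}
\ell(s)\le2\ell(s-c_0/2)+C(s).
\end{equation}

To prove \eqref{induct}, let $c$ be admissible with $\Delta t\le s$. If $c$ avoids $\{r\le R_1\}$, its length is at most $Cs$. Otherwise let $p$ and $p'$ be its first and last points on $\{r=R_1\}$, and let $\ell_0$ be its length between them. We may assume $\ell_0>0$. By \eqref{QM}, the two outer arcs have $\Delta t\le s+C$, and so length at most $C(s)$.

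Since $\T$ is timelike near $p'$, there is a coordinate ball
\begin{equation*}
Q\subseteq\{t=t(p')+c_0/4,\ R_1-1<r<R_1\},
\end{equation*}
of fixed radius, whose points are joined from $p'$ and to $p''=\phi_{c_0/2}(p')$ by timelike curves in $\{r<R_2\}$. Consider all the curves which maximize length from $p$ to a point of $Q$, among causal curves in $\{r\le R_2\}$. They exist for every point of $Q$, and have length at least $\ell_0$.

Suppose that one of these maximizers touches $\{r=R_2\}$. We complete it by the first outer arc, a curve to $p''$, and the translate of the second outer arc. The result has $\Delta t\le s+c_0/2$. The point of contact cuts it into two admissible curves, each of which has $\Delta t\geq c_0$ by (ii). Each therefore has $\Delta t\le s-c_0/2$, and $\ell_0\le2\ell(s-c_0/2)$.

Otherwise all the maximizers are timelike geodesics in $\{r<R_2\}$, and we argue as in the volume growth theorem of Calabi and Yau \cite{Ya}. The maximizers have no interior conjugate points, and their interiors are disjoint. Since $Q$ is achronal, each of them is determined by its unit initial velocity $X$. Let $l(X)\geq\ell_0$ be its length, and let $\mathcal J(X,l)$ be the Jacobian of $(X,l)\mapsto\exp_p(lX)$. By Raychaudhuri's equation and Proposition \ref{fieldeq}, $\mathcal J^{1/4}$ is concave in $l$. The maximizers therefore fill a volume
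\begin{equation*}
\int\!\!\int_0^{l(X)}\mathcal J(X,l)\,dl\,dX\geq\frac{\ell_0}{5}\int\mathcal J(X,l(X))\,dX\geq\frac{\ell_0}{5}|Q|.
\end{equation*}
In the last step we used the area formula, and the fact that the inner product of two unit timelike vectors has modulus at least $1$.

On the other hand, the maximizers lie in $J^+(p)\cap J^-(p'')\cap\{r\le R_2\}$. If this set contains $z$ and $\phi_a(z)$, then $\phi_{-a}(p'')\in J^+(p)$, so $a\le s+C$ by \eqref{QM}. Its volume is thus at most $C(s)$. Hence $\ell_0\le C(s)$, and \eqref{induct} follows.
\end{proof}

In the rest of this subsection the metric is $\g_{\la_*}$. We fix a stationary future timelike vector-field $n$ with $\g_{\la_*}(n,L_{\la_*})=-1$ on $\HH$. We parametrize causal curves by $\g_{\la_*}(\dot c,n)=-1$, and call the size $\Lambda$ of the parameter interval the \emph{duration}. At each point the allowed velocities form a compact convex set, so this parametrization is preserved by uniform limits.

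\begin{lemma}\label{linear}
There are $c_1,C>0$ such that $\Delta t\geq c_1\Lambda-C$ for every causal curve in $\{r\le R_2\}$. If both endpoints lie on $\{r=R_2\}$, then $\Delta t\geq c_1\Lambda$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{linear}]
Let $c$ be a null geodesic, so $\D_{\dot c}\dot c=k\dot c$. We move $c(s)$ by $-y(s)$ along the flow of $n$, and call the new curve $c_y$. Since $(\Lie_n\g_{\la_*})(\dot c,\dot c)=2k$,
\begin{equation}\label{push}
\g_{\la_*}(\dot c_y,\dot c_y)=2(y'-ky)+O(y^2+y'^2).
\end{equation}
Variations of this kind appear in \cite[Lemma 8.5.5]{HE}.

We show first that no causal curve of infinite future duration stays in a compact subset of $\E$. Given such a curve, let $c$ be a limit of its shifts in parameter, tending to infinity. If two nearby points of $c$ were joined by a short timelike segment, the same would hold, with length bounded below, for infinitely many disjoint arcs of the original curve. By push-up this contradicts Lemma \ref{length}. So $c$ is a null geodesic, and $k$ is bounded.

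Let $a(s)$ be an affine parameter, $a''=ka'$. Let $a_0=a(0)$ if $a$ is unbounded, and $a_0=a(\infty)$ otherwise. In both cases $a'/(a-a_0)$ is bounded and not integrable on $[1,\infty)$. For $y=\eta a'/(a-a_0)$ the right side of \eqref{push} is $-2y^2/\eta+O(y^2)$. If $\eta>0$ is small, $c_y$ is then a timelike curve of infinite length in a compact subset of $\E$. This contradicts Lemma \ref{length}.

Next let $c$ be a generator of $\HH$. Then $k$ has a positive lower bound, by Lemma \ref{horizon}. For a small constant $y>0$, the curve $c_y$ is uniformly timelike and lies over a fixed compact subset of $\Sigma\setminus S$. For small $\eta>0$ the curve $\phi_{-\eta s}(c_y(s))$ is still timelike. Applying \eqref{QM} to it, we get $\Delta t\geq\eta\Lambda-C$ along the generators.

Choose $\Lambda_0$ such that $\Delta t\geq2$ on all arcs of generators of duration $\Lambda_0$. By the limit curve theorem, $\Delta t\geq1$ on all causal arcs of duration $\Lambda_0$ in a thin collar $\{\rho\le\rho_0\}$. Hence $\Delta t\geq-C$ for causal curves in the collar. Cutting a curve at its first and last points in $\{\rho\geq\rho_0\}$ and using \eqref{QM}, we get $\Delta t\geq-C$ for all causal curves in $\{r\le R_2\}$.

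Suppose now that there are causal curves in $\{r\le R_2\}$ with $\Delta t\le1$ and arbitrarily large duration. After translation they stay in a compact subset of $\M$, by the last inequality, so they have a limit of infinite duration in this set. By the first step, the limit meets $\HH$ or accumulates on it. A further limit is then a generator with $t$ bounded, which we have excluded. This proves the first assertion. The second follows from the first and (ii) if the curve meets $\{r\le R_1\}$, and from (i) if it does not, after decreasing $c_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{closed}]
We use a duality argument of Sullivan \cite{Su}. Let $K=\{r\le R_2\}\subseteq\Sigma$, and let $\mathcal V$ be the compact set of allowed velocities over $K$, modulo $\phi_s$. We claim that $dt+du>0$ on $\mathcal V$ for some $u\in C^\infty(K)$ which vanishes on $\{r=R_2\}$. If not, the Hahn--Banach theorem gives a probability measure on $\mathcal V$ for which all such $du$ have mean zero and $dt$ has mean at most zero. Let $m$ be its projection to $K$, and let $X(x)\in\mathcal V$ be its barycenter over $x$. Then
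\begin{equation}\label{cycle}
\int du(X)\,dm=0\ \text{ whenever }u|_{r=R_2}=0,\qquad \int dt(X)\,dm\le0.
\end{equation}

Let $\iota:K\to\RRR^d$ be a smooth map which vanishes exactly on $\{r=R_2\}$ and is an embedding elsewhere. By \eqref{cycle}, $\iota_*m$ is a time-independent solution of the continuity equation with a bounded velocity field, equal to $\iota_*X$ away from $0$. The superposition principle \cite[Theorem 8.2.1]{AGS} gives, for each $\Lambda$, a probability measure on integral curves $[0,\Lambda]\to\iota(K)$ of this field whose marginal at every time is $\iota_*m$.

On each maximal interval where such a curve avoids $0$, it is the image of a causal curve with velocity $X$. With at most two exceptions, these causal curves have both endpoints on $\{r=R_2\}$. We apply Lemma \ref{linear}, sum over the intervals, average, and let $\Lambda\to\infty$. The result is
\begin{equation*}
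\int_{r<R_2}dt(X)\,dm\geq c_1m(\{r<R_2\}).
\end{equation*}
Since $dt(X)>0$ on $\{r=R_2\}$, this contradicts \eqref{cycle} and proves the claim.

We extend $u$ by zero and mollify it near $\{r=R_2\}$. By (i) and the convexity of the cone of temporal covectors, $t+u$ remains temporal.
\end{proof}

\subsection{The limit $\la\to1$}

If $\la_*<1$, then (i) is clear. A curve as in (ii) has $\Delta t\geq c(R'-R)-C_R$, by asymptotic flatness and \eqref{QM}, so (ii) holds as well. Therefore
\begin{equation}\label{below1}
[0,1)\subseteq\II,
\end{equation}
for both orientations. In view of Lemma \ref{fless}, Theorem \ref{causal} follows from the next two lemmas.

For the limit metric in \eqref{bmpv}, the Hopf vector-field dual to $\si$ has squared norm $((1+Y)^3-j^2)/(1+Y)^2$. Its orbits are closed, so \eqref{below1} implies $j\le1$. The spheres of constant $(\tau,Y)$ are then spacelike and homogeneous, with area
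\begin{equation}\label{area}
2\pi^2\sqrt{(1+Y)^3-j^2}.
\end{equation}
This has positive derivative in $Y$, so their outgoing future null expansion is positive and their ingoing one is negative. For fixed $Y>0$ and $\la$ close to $1$, the same is true of the sphere
\begin{equation*}
\CC_{\la,Y}=\{t=0,\ r^2=Y/(1-\la^2)\}
\end{equation*}
in $(\M,\g_\la)$, and its area tends to \eqref{area} as $\la\to1$.

\begin{lemma}\label{jless}
For the orientation of Lemma \ref{horizon} we have $j<1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{jless}]
Fix $Y>0$ and $\la<1$ close to $1$, and let $t+u$ be temporal for $\g_\la$. Let $G$ be the closed part of $\{t=0\}$ outside $\CC=\CC_{\la,Y}$. It is spacelike, since $j\le1$ and $H\geq(1+Y-o(1))r^{-2}$ on $G$. The set $J^-(G)$ is closed and disjoint from $\HH$.

Identify the slices $\{t+u=-s\}$ with $\Sigma$; their induced metric does not depend on $s$. Any compact subset of $\Sigma\setminus S$ lies in $I^-(G)$ when $s$ is large. For such $s$, the set $\partial J^-(G)$ meets every normal segment of a given thin collar of $S$. By Lemma \ref{horizon}, its intersection with the collar has three-dimensional Hausdorff measure at least $\mathfrak a-o(1)$, as the collar shrinks.

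By push-up, each point of this intersection lies on a null geodesic which reaches $\CC$ along the outgoing normal, with no focal point in between. The expansion of this congruence is positive at $\CC$, and so also before $\CC$, by Raychaudhuri's equation. The intersection therefore has measure at most $|\CC|$. Thus $\mathfrak a\le|\CC_{\la,Y}|$. Letting $\la\to1$ and then $Y\to0$ gives $0<\mathfrak a\le2\pi^2\sqrt{1-j^2}$.
\end{proof}

\begin{lemma}\label{atone}
For any orientation with $j<1$ we have $1\in\II$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{atone}]
Let $\la_n\uparrow1$ and $r_n=(1-\la_n^2)^{-1/2}$. Since $j<1$, there is $c_2>0$ such that, for $R$ and $n$ large, causal curves of $\g_{\la_n}$ and of $\g_1$ satisfy
\begin{equation}\label{far}
\dot t\geq c_2r^{-3}|\dot x|\qquad\text{ in }\{r\geq R\}.
\end{equation}
This gives (i) in Proposition \ref{closed}. We claim that a $\g_{\la_n}$-causal curve with endpoints on $\{r=r_n\}$ which meets $\{r\le R\}$ satisfies
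\begin{equation}\label{delay}
\Delta t\geq c_2(R^{-2}-r_n^{-2}).
\end{equation}

The argument is a null version of Frankel's \cite{Fr}. Let $c$ minimize $\Delta t$ among these curves. It exists because $\la_n\in\II$, and we may assume that it goes from $\CC=\CC_{\la_n,1}$ to $\CC'=\phi_{\Delta t}(\CC)$. If $c$ stays in $\{r\geq R\}$, then \eqref{delay} follows from \eqref{far}. Otherwise every nearby curve also meets $\{r\le R\}$, so there is no nearby timelike curve from $\CC$ to $\CC'$. Hence $c$ is a null geodesic orthogonal to both spheres, with no interior focal points. It leaves $\CC$ inward and reaches $\CC'$ outward, since an initial or final arc in $\{r\geq r_n\}$ could be removed.

Near an interior point of $c$, the normal congruences of $\CC$ and $\CC'$ form smooth null hypersurfaces $\Pi$ and $\Pi'$, tangent along $c$. By Raychaudhuri's equation $\Pi$ has negative expansion and $\Pi'$ has positive expansion. But no nearby point of $\Pi'$ is in the local timelike future of $\Pi$. So $\Pi$ lies on the future side of $\Pi'$, and its expansion is at least that of $\Pi'$. This contradiction proves \eqref{delay}.

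Radial segments in $\{R\le r\le r_n\}$ lift, in both directions, to timelike curves with $\dot t\le Cr^{-3}|\dot r|$. Adding two of them to a causal curve which has endpoints on $\{r=R'\}$ and meets $\{r\le R\}$, we find that this curve has
\begin{equation*}
\Delta t\geq c_2(R^{-2}-r_n^{-2})-CR'^{-2}.
\end{equation*}
For $R'$ and $n$ large this gives (ii), since arcs in $\{r\geq R'\}$ have $\Delta t\geq0$. The lemma follows from Proposition \ref{closed}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

Since $\Sigma$ is simply connected, Lefschetz duality shows that $H_2(\Sigma;\mathbb Z)$ is free. If $H^2(\Sigma;\RRR)=0$ it therefore vanishes, so $\Sigma$ is spin and $\Omega$ is exact. It suffices to prove the theorem under these last two assumptions.

We fix any orientation with $j<1$; there is one, by Lemma \ref{jless}. In this section $\la=1$, $F=dA_1$, and $\D$, $L$ and all metric operations refer to $\g_1$ unless we say otherwise. By Lemma \ref{atone} there is a spacelike hypersurface $\Sigma_1=\{t+u=0\}$, which coincides with $\{t=0\}$ for large $r$. Let $n$ be its future unit normal. By \eqref{throat}, the end of $\Sigma_1$ is asymptotic to the cylinder
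\begin{equation*}
(d\log r)^2+g_{S^3}-j^2\si^2,
\end{equation*}
and the angle between $n$ and $e_0=\T/N$ is bounded there. The slice $\{\tau=0\}$ is maximal for $\g_\infty$, because its shift is a constant multiple of $Y$ times the Hopf vector-field, and so is divergence free. Hence the mean curvature $\mathrm{tr}\,k$ of $\Sigma_1$ tends to zero at infinity.

We construct a parallel spinor along $\Sigma_1$, then a Killing vector-field on $\M$, and finally use its flow to identify the metric.

\subsection{Spinorial equations}

Let $\SSS$ be the spinor bundle of $(\M,\g_1)$, of complex rank $4$. Our conventions are $X\cdot X=-\g_1(X,X)$, and $e_0e_1e_2e_3e_4=-1$ for positive orthonormal frames. Forms act through the metric. The bundle $\SSS$ has a parallel indefinite Hermitian form $(\cdot,\cdot)$, for which forms of degree $0,1,4$ are symmetric and forms of degree $2,3$ are antisymmetric. The form $\langle\cdot,\cdot\rangle=(n\,\cdot,\cdot)$ is positive. We use the connection of \cite{GKLTT},
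\begin{equation}\label{conn}
\Dh_X=\D_X+\AAA_X,\qquad \AAA_X=\tfrac18(3F\cdot X-X\cdot F)=\tfrac14X\wedge F+\tfrac12i_XF,
\end{equation}
and denote its curvature by $\RR$. Along $\Sigma_1$ let $\DD=\sum_{i=1}^4e_i\Dh_{e_i}$, for a tangent orthonormal frame.

We recall the two identities on which \cite{GKLTT} rests. Using $e^b\omega e_b=(-1)^{p+1}(5-2p)\omega$ for $p$-forms $\omega$, one computes
\begin{equation*}
e^b\RR(X,e_b)=-\tfrac12\big(\Ric(\g_1)-\tfrac32F\circ F+\tfrac12|F|^2\g_1\big)(X)-\tfrac18(3\Theta\cdot X+X\cdot\Theta),
\end{equation*}
where $\Theta=F\wedge F-\D^bF_{bc}\,e^c$. By the second equation in \eqref{sugra} and our conventions, $\Theta$ acts as zero. Thus
\begin{equation}\label{integr}
e^b\RR(X,e_b)=0.
\end{equation}
Also, $(e^a\wedge e^b\wedge e^c)\AAA_{e_b}$ has only parts of degree $0$ and $4$, so it is symmetric. Taking the divergence of the $2$-form $\mathrm{Re}(\eps,e^a\wedge e^b\wedge e^c\,\Dh_c\eps)$ and using \eqref{integr}, one obtains the Witten identity on $\Sigma_1$,
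\begin{equation}\label{witten}
|\Dh\eps|^2-|\DD\eps|^2=\mathrm{div}\,\mathcal U,\qquad \mathcal U_i=\mathrm{Re}\sum_{l\neq i}\langle\eps,e_ie_l\Dh_{e_l}\eps\rangle.
\end{equation}
Here and in the norms below, $\Dh\eps$ contains only derivatives tangent to $\Sigma_1$.

Along $\HH$ let $\SSS_L\subseteq\SSS$ be the kernel of multiplication by $L$. It is also the image of $L$, so $(\cdot,\cdot)$ vanishes on it.

\begin{lemma}\label{bdry}
If $X$ is tangent to $\HH$, then $\Dh_X$ preserves $\SSS_L$. If $\eps\in\SSS_L$ along $\partial\Sigma_1$, then the normal component of $\mathcal U$ vanishes there.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bdry}]
Since $\HH$ is non-expanding, Raychaudhuri's equation shows that it is shear free and that $\frac32|i_LF|^2=\Ric(\g_1)(L,L)=0$. So $\D_XL$ and $F\cdot L-L\cdot F=2i_LF$ are multiples of $L$. As $X$ anticommutes with $L$, each of $\D_X$, $F$ and $X$ preserves $\SSS_L$. If $\nu$ is the unit normal of $\partial\Sigma_1$ in $\Sigma_1$, then $n\cdot\nu$ also preserves $\SSS_L$. Hence $\mathcal U(\nu)$ is a sum of products $(\cdot,\cdot)$ of elements of $\SSS_L$.
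\end{proof}

On the end we use the notation \eqref{fields}, with $z=v$, and split $\SSS=\SSS^+\oplus\SSS^-$ according to $e_0=\pm1$. Self-dual forms annihilate $\SSS^-$, and anti-self-dual forms annihilate $\SSS^+$. For $X\perp\T$ we have $\D_Xe_0=-\frac12i_XW$, and $\D_{e_0}e_0=d\log N$. For stationary sections $\eps_\pm$ of $\SSS^\pm$, \eqref{conn} becomes
\begin{equation}\label{split}
\begin{split}
\Dh_X\eps_\pm&=\big(\nabla^h_X\mp\tfrac14X\wedge E\mp\tfrac12E(X)\big)\eps_\pm\\
&\quad+\tfrac18\big((3M\mp W)\cdot X-X\cdot(M\mp W)\big)\eps_\pm,\\
\Dh_{e_0}\eps_\pm&=\tfrac12(\pm d\log N-E)\eps_\pm-\tfrac14(W\mp M)\eps_\pm.
\end{split}
\end{equation}
Since $E=d\log\frac{1+v}{1-v}$, the operator $\nabla^\pm_X=\nabla^h_X\mp\frac14X\wedge E$ is the spin connection of the metric $(1\pm v)^2\ga$. From \eqref{fields},
\begin{equation}\label{cancel}
\begin{split}
&(W-M)^+=(1-v)w^+,\qquad (3M-W)^-=-\frac{(1-v)^2}{1+v}w^-,\\
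&d\log N-E=\frac{1-v}{v(1+v)}dv.
\end{split}
\end{equation}
By {\bf AF}, the quantities $1-v$, $|dv|_h$ and $|w|_h$ are $O(r^{-2})$. So the three expressions in \eqref{cancel} have $h$-norm $O(r^{-4})$. Also $|W|_h$ and $|M|_h$ are bounded, while $|E|_h$ and $E(r\partial_r)$ tend to $2$.

\begin{proposition}\label{spinor}
There is a smooth spinor $\eps\neq0$ along $\Sigma_1$, with $\eps\in\SSS_L$ on $\partial\Sigma_1$, such that $\Dh_X\eps=0$ for all $X$ tangent to $\Sigma_1$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{spinor}]
Let $\mathsf H$ be the space of spinors in $H^1(\Sigma_1)$ with boundary values in $\SSS_L$. By \eqref{witten}, Lemma \ref{bdry} and density, $\|\DD\zeta\|_{L^2}=\|\Dh\zeta\|_{L^2}$ for $\zeta\in\mathsf H$. A nonzero element of the kernel of $\DD$ in $\mathsf H$ would prove the proposition. So we may assume that $\DD:\mathsf H\to L^2$ is injective, and we show that it is onto.

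Let $s=\log r$. By \eqref{split}, the two components of $\Dh_{\partial_s}\zeta$ are
\begin{equation*}
(\nabla^-_s+1)\zeta_-+o(1)\zeta\qquad\text{ and }\qquad(\nabla_s^+-1)\zeta_++O(1)\zeta_-+o(1)\zeta.
\end{equation*}
The operators $\nabla_s^\pm$ are antisymmetric in $L^2(ds)$. Estimating first $\zeta_-$ and then $\zeta_+$, we get $\|\zeta\|_{L^2}\le C\|\Dh\zeta\|_{L^2}$ for $\zeta$ supported far out. Therefore, for some $R$,
\begin{equation*}
\|\zeta\|_{H^1}\le C\|\DD\zeta\|_{L^2}+C\|\zeta\|_{L^2(r\le R)},\qquad\zeta\in\mathsf H,
\end{equation*}
so $\DD$ has closed range.

If $E'$, $M'$ are the electric and magnetic parts of $F$ relative to $n$, and $\DD_0$ is the intrinsic Dirac operator of $\Sigma_1$, then
\begin{equation*}
\DD=\DD_0-\tfrac12(\mathrm{tr}\,k)\,n+\tfrac14E'\cdot n+\tfrac12M'.
\end{equation*}
The last term is antisymmetric for $\langle\cdot,\cdot\rangle$ and the others are symmetric, so the formal adjoint is $\DD^*=-n\DD n-(\mathrm{tr}\,k)n$. Let $\mathsf U=\exp(\frac{i\pi}{2}\chi n)$, where $\chi=0$ near $\partial\Sigma_1$ and $\chi=1$ near infinity. Then $\mathsf U$ is an automorphism of $\mathsf H$, and $\mathsf Ue_i\mathsf U=e_i$. The difference $\DD^*-\mathsf U\DD\mathsf U$ has order zero and tends to zero at infinity, so it is compact from $\mathsf H$ to $L^2$. Hence $\DD$ and $\DD^*$ are semi-Fredholm operators on $\mathsf H$, with finite-dimensional kernels and the same index.

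Our boundary condition is the chirality condition of \cite{GHHP}, which is elliptic and self-adjoint. By boundary regularity \cite{BaBa}, and interior estimates on the cylinder, the cokernel of each of the two operators is the kernel of the other. So their indices are also opposite. Thus $\DD$ has index zero, and is onto.

By {\bf AF}, $(1+v)^2\ga=4\delta+O_4(r^{-3})$. Let $\psi$ be a stationary unit section of $\SSS^+$ with constant components in the frame obtained by orthonormalizing the coordinate frame for this metric. Then $|\nabla^+\psi|_h=O(r^{-3})$. Let $\eps_0$ vanish near $\partial\Sigma_1$ and equal $(\frac{1+v}{1-v})^{1/2}\psi$ for large $r$. By \eqref{split} and \eqref{cancel},
\begin{equation*}
|\eps_0|=O(r),\qquad|\Dh\eps_0|=O(r^{-2}).
\end{equation*}
Thus $\Dh\eps_0\in L^2$, and the flux of the corresponding $\mathcal U$ through large spheres is $O(r^{-1})$. It follows from \eqref{witten} that
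\begin{equation*}
\|\Dh(\eps_0+\zeta)\|_{L^2}=\|\DD(\eps_0+\zeta)\|_{L^2},
\end{equation*}
first for smooth, compactly supported $\zeta\in\mathsf H$, and then for all $\zeta\in\mathsf H$. We solve $\DD\zeta=-\DD\eps_0$. Then $\eps=\eps_0+\zeta$ is parallel, hence smooth, and $\eps\neq0$ because $\eps_0\notin L^2$.
\end{proof}

\subsection{The Killing vector-field}

\begin{proposition}\label{killing}
There are a nowhere vanishing, future causal vector-field $V$ on $\M$, a smooth function $\varphi$, and a constant $\kappa>0$ such that
\begin{align}
&\Lie_V\g_1=0,\qquad i_VF=-d\varphi,\qquad \g_1(V,V)=-\varphi^2,\label{V1}\\
&[\T,V]=-\kappa V,\qquad \T(\varphi)=-\kappa\varphi.\label{V2}
\end{align}
On $\HH$, $V$ is tangent to the generators and $\varphi=0$. On the end, as $r\to\infty$,
\begin{equation}\label{V3}
\varphi=e^{-\kappa t}N(1+o(1)),\qquad V=\varphi\,(e_0+o(1)),
\end{equation}
where the errors are stationary and are measured in orthonormal frames containing $e_0$.
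\end{proposition}

\begin{proof}[Proof of Proposition \ref{killing}]
Let $\mathcal K$ be the space of spinors which are parallel along $\Sigma_1$ and lie in $\SSS_L$ on the boundary. It is finite-dimensional, and nonzero by Proposition \ref{spinor}. The difference $\NN=\Dh_\T-\Lie_\T$ is a stationary endomorphism of $\SSS$. It preserves $\SSS_L$, by Lemma \ref{bdry}. Since $\Dh$ is stationary, $\Dh_X\NN=\RR(X,\T)$.

If $\eps\in\mathcal K$, then $\RR(X,X')\eps=0$ for $X,X'$ tangent to $\Sigma_1$. By \eqref{integr} also $\RR(X,n)\eps=0$. Therefore $\NN\eps\in\mathcal K$. We choose an eigenvector $\eps\in\mathcal K$, $\NN\eps=-\alpha\eps$, and extend it to $\M$ by $\Lie_\T\eps=\alpha\eps$. Then $\Dh\eps=0$ on $\M$, in all directions. In particular $\eps$ has no zeros.

As in \cite{GGHPR}, let $\varphi=(\eps,\eps)$ and $\g_1(V,X)=-(X\eps,\eps)$. We have
\begin{equation*}
X(\varphi)=-2\mathrm{Re}(\AAA_X\eps,\eps)=F(X,V),\qquad\g_1(\D_XV,X)=2\mathrm{Re}(X\AAA_X\eps,\eps)=0,
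\end{equation*}
the latter because $X\AAA_X$ is a $2$-form. Split $\eps=\eps_++\eps_-$ with respect to any future unit vector. Then $\varphi=|\eps_+|^2-|\eps_-|^2$, the time component of $V$ is $|\eps_+|^2+|\eps_-|^2$, and its spatial part has norm $2|\eps_+||\eps_-|$. So $V$ is future causal and \eqref{V1} holds. Also \eqref{V2} holds, with $\kappa=-2\mathrm{Re}\,\alpha$.

On $\HH$ we have $\g_1(V,L)=0$. So $\varphi=0$ and $V=\beta L$ there, where $e^{\kappa t}\beta$ is positive and stationary. Since $\D_VV=\varphi\D\varphi=0$ on $\HH$, non-degeneracy gives $L(\log\beta)\le-c<0$. Thus $\beta\to0$ along the flow of $L$, while $t\to\infty$. Hence $\kappa>0$.

On the end, the $\SSS^+$ component of $\NN\eps=-\alpha\eps$ is, by \eqref{split},
\begin{equation*}
\tfrac12(d\log N+E)\eps_-+\tfrac14(W-M)\eps_+=\alpha N^{-1}\eps_+.
\end{equation*}
Since $|d\log N+E|_h\to4$ and $N\sim r^2$, we get $|\eps_-|\le Cr^{-2}|\eps_+|$. So $\varphi>0$ and $V=\varphi(e_0+O(r^{-2}))$ for large $r$. By \eqref{V1} and \eqref{cancel}, $d\log(\varphi/N)=O(r^{-2})$ on the cylindrical end of $\Sigma_1$. Hence $\varphi/N$ has a positive limit there, which we normalize to be $1$.
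\end{proof}

\subsection{The space-time metric}

The vector-field $\Gamma=\tau\partial_\tau-Y\partial_Y$ preserves $\g_\infty$ and $A_\infty$. With $\jmath=\sqrt{1-j^2}$ and $\varsigma=\jmath/(2Y)$, we can write \eqref{throat} as
\begin{equation}\label{ads}
\g_\infty=\frac{-d\tau^2+d\varsigma^2}{4\varsigma^2}+(g_{S^3}-\si^2)+\jmath^2\big(\si-j\jmath^{-2}Yd\tau\big)^2.
\end{equation}
Let $\WW=\{\tau>\varsigma\}\subseteq\BB$. Let $\xi$ be the Hopf vector-field dual to $\si$, and let $\bar\xi$ be a unit Hopf vector-field in the other factor of $\mathfrak{so}(4)$, with dual form $\bar\si$. All such pairs $(\xi,\bar\xi)$ are conjugate under $O(4)$.

\begin{proposition}\label{model}
We have $j_-<1$, and there is a diffeomorphism $\Psi:\E\to\WW$ which takes $\g_1$ to $\g_\infty$, $F$ to $dA_\infty$, and $\T$ to
\begin{equation*}
\T_\infty=\sqrt{1-j_-^2}\;\Gamma+\tfrac12j_-\bar\xi.
\end{equation*}
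It takes $H^{-1}$ to $A_\infty(\T_\infty)+\frac12$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{model}]
\emph{Step 1: the flow of $V$.} By \eqref{V1} and \eqref{V2}, $V(\varphi)=0$ and
\begin{equation*}
V(\g_1(\T,\T))=2\kappa\g_1(V,\T),\qquad V(\g_1(V,\T))=-\kappa\varphi^2.
\end{equation*}
So $f/H^2=-\g_1(\T,\T)$ is a polynomial of degree at most two along each orbit of $V$, with quadratic coefficient $\kappa^2\varphi^2$. This function is proper on $\Sigma$. Moreover $V(e^{\kappa(t+u)})$ is positive and bounded, and $V$ is tangent to $\HH$. The flow of $V$ is therefore defined on $\E$ for all positive times. It preserves $\g_1$ and $F$, and $r\to\infty$ along every orbit on which $\varphi\neq0$.

Let $O$ be the component of $\{\varphi>0\}$ which contains all points with $r$ large, and fix $p\in O$. Let $(t_m,r_m)$ be the values of $(t,r)$ at the image of $p$ under the time $m$ flow of $V$. Let $\Psi_m$ be this flow, followed by $\phi_{-t_m}$ and by $\delta_{r_m}^{-1}$. The Riemannian metric $\g_1+2\varphi^{-2}V^\flat\otimes V^\flat$ on $O$ is invariant under $V$ and $\T$. By \eqref{throat} and \eqref{V3}, its pull-backs by $\delta_{r_m}$ converge locally uniformly to the complete metric $\g_\infty+2A_\infty^2$. Since $\Psi_m(p)\in\{0\}\times S^3$, on every compact subset of $O$ the maps $\Psi_m$ are defined for large $m$ and are bounded in $C^1$. The transformation law of the Christoffel symbols and \eqref{throat} then bound them in $C^3$.

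A subsequence converges to a local isometry $\Psi:(O,\g_1)\to(\BB,\g_\infty)$ with $\Psi^*dA_\infty=F$. It is injective, being a local diffeomorphism and a locally uniform limit of injective maps. Both flows take $V$ to constant multiples of itself, so \eqref{V3} shows that $\Psi_*V$ is a positive constant multiple of $\partial_\tau$. After multiplying $V$ and $\varphi$ by a constant, we have $\Psi_*V=\partial_\tau$ and $\varphi=Y\circ\Psi$.

\emph{Step 2: $O=\E$.} By \eqref{ads}, in $O$ we have $|d\varphi|^2=4\varphi^2$, and the endomorphism $F$ has the real eigenvalues $\pm2\jmath\neq0$. Both facts persist on $\partial O\cap\E$. The kernel of $F$ is orthogonal to the two corresponding null eigenvectors, so it is spacelike. Hence $d\varphi=-i_VF$ is nonzero and null on $\partial O\cap\E$. A component of this set would thus be a closed, stationary, null hypersurface in $\E$. It would separate $\E$, which is simply connected, and timelike curves could cross it in only one direction. This contradicts the fact that any two orbits of $\T$ in $\E$ are joined by a timelike curve. So $O=\E$.

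\emph{Step 3: the vector-field $\T$.} Since $(\BB,\g_\infty)$ is analytic and simply connected, the Killing vector-field $\Psi_*\T$ extends to $\BB$, by Nomizu's theorem \cite{No}. By \eqref{V2}, $\Psi_*\T-\kappa\Gamma$ commutes with $\partial_\tau$. It therefore preserves $Y$, the quotient metric $dY^2/4Y^2+g_{S^3}$, and the form $j\,d(\si/Y)$. So it is the sum of a constant multiple of $\partial_\tau$ and a rotation $Z\in\mathfrak{so}(4)$ which preserves $j\si$. After a translation in $\tau$ and a rotation,
\begin{equation*}
\Psi_*\T=\kappa\Gamma+Z,\qquad Z=\tfrac12(k'\xi+k\bar\xi),\qquad k\geq0.
\end{equation*}
From now on we identify $\E$ with its image. Let $U=A_\infty(\T)=\kappa\tau Y+j\si(Z)$. Since $i_\T F=-d\Phi=-dU$, the difference $\Phi-U$ is constant. On the other hand
\begin{equation*}
\big(\Phi+\tfrac12\big)^2-\tfrac14=\frac{f}{H^2}=-\g_\infty(\T,\T)=U^2-\frac{\kappa^2}{4}-|Z|^2_{S^3}.
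\end{equation*}
Differentiating in $\tau$ gives $\Phi+\frac12=U$. Therefore
\begin{equation}\label{constraints}
H^{-1}=U+\tfrac12,\qquad \kappa^2+4|Z|^2_{S^3}=1.
\end{equation}

\emph{Step 4: the image is $\WW$.} Points with $r$ large have $U$ large, and so lie in $\WW$. Every point of $\E$ is in the future of such a point, and $\tau-\varsigma$ increases along timelike curves. Hence $\E\subseteq\WW$.

Next consider a compact timelike curve in $\BB$ which starts in $\E$. Along its maximal initial arc in $\E$, the function $r$ is bounded, since $\g_1(\T,\T)$ is. Also $t+u$ increases, and $\varphi=Y$ is bounded away from $0$. Now $\varphi=e^{-\kappa(t+u)}\varphi_0$, where $\varphi_0$ is continuous on $\Sigma$ and vanishes on $S$. So $t+u$ is bounded, $\varphi_0$ is bounded away from $0$, and the arc stays in a compact subset of $\E$. Thus the whole curve lies in $\E$, i.e. $\E$ contains its own timelike future in $\BB$.

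Flowing backwards along $\T$, we find points of $\E$ with $(\tau,\varsigma)$ arbitrarily close to $(0,0)$. By \eqref{ads}, a timelike curve at fixed $\varsigma$ can reach any point of $S^3$ while $\tau$ increases by $O(\varsigma)$. Every timelike curve in the $(\tau,\varsigma)$ half-plane also has a timelike lift through any point above it. So every point of $\WW$ is in the future of a point of $\E$, and $\E=\WW$.

\emph{Step 5: the constants $k$ and $k'$.} The $\g_1$-dual of $\T$ is
\begin{equation*}
-N^2\theta'=-UA_\infty-\frac{\kappa\,dY}{4Y}+\frac12(k'\si+k\bar\si),\qquad N^2=U^2-\frac14.
\end{equation*}
Since $B=A_1-\Phi\theta'$ and $\Phi=HN^2$, \eqref{constraints} gives
\begin{equation*}
\Omega=dB=\frac12\,d\Big[H\Big(A_\infty-\frac{\kappa\,dY}{2Y}+k'\si+k\bar\si\Big)\Big].
\end{equation*}
We restrict to the hypersurface $\{\tau=1\}$, which is transversal to $\T$, and let $\varrho^2=\kappa Y\to\infty$. Then $H\sim\varrho^{-2}$, and $\ga=H^{-1}(\g_1+N^2\theta'^2)$ is asymptotic to $d\varrho^2+\varrho^2g_{S^3}$. Up to errors of $\ga$-norm $o(\varrho^{-4})$,
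\begin{equation*}
\Omega=\tfrac12(j+k')\,d(\varrho^{-2}\si)+\tfrac12k\,d(\varrho^{-2}\bar\si),\qquad d\theta'=j\,d(\varrho^{-2}\si).
\end{equation*}
The two forms $d(\varrho^{-2}\si)$ and $d(\varrho^{-2}\bar\si)$ have opposite dualities. To the same order, $d\theta'=v^{-3}*_\ga\Omega+\Omega=2\Omega^+$. If $j\neq0$, it follows that $d(\varrho^{-2}\si)$ is the self-dual one and $k'=0$. If $j=0$, then $kk'=0$ because $|Z|$ is constant, and we may assume $k'=0$ after applying an element of $O(4)$. In both cases \eqref{jinv} gives $k=j_-$. Finally \eqref{constraints} gives $\kappa^2+j_-^2=1$.
\end{proof}

It remains to undo the transformation \eqref{family}.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{model}, the data $(\E,\g_1,F,\T,H)$ are determined up to diffeomorphism by the pair $(j_+,j_-)\in[0,1)^2$. So are $f=1-H$ and, on the dense set $\{f\neq0\}$, the fields $\theta'$ and $h$. Since $\theta=\theta'-B=H^{-1}\theta'-A_1$, we have
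\begin{equation}\label{inverse}
\g=-f\,(H^{-1}\theta'-A_1)^2+H^{-1}h.
\end{equation}
Here $A_1$ is a primitive of $F$ with $A_1(\T)=f/H$. As $\WW$ is simply connected, two such primitives differ by $d\chi$, with $\chi$ stationary. The two metrics \eqref{inverse} are then related by the diffeomorphism $p\mapsto\phi_{\chi(p)}(p)$, which preserves $\T$. Hence $(\E,\g,\T)$ is determined up to isometry by $(j_+,j_-)$.

Let $a=(j_++j_-)/2$ and $b=(j_+-j_-)/2$. Then $|a|+|b|=\max(j_+,j_-)<1$. The Myers--Perry exterior with these parameters and $\mu=1$ is a regular stationary exterior with $\Sigma\simeq[0,\infty)\times S^3$. For a suitable orientation it has the same pair $(j_+,j_-)$, so the preceding argument applies to it as well. It is therefore isometric to $(\E,\g)$, by an isometry which preserves $\T$.
\end{proof}

\end{document}
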